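\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ad}{\operatorname{ad}}
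\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}

\title{Mixing of vorticity for the stochastic 2D Euler equations\\
with arbitrarily weak smooth transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the long-time behaviour of the two-dimensional Euler equations under a fixed, spatially smooth transport noise of arbitrarily small amplitude. On the sphere, every isotropic noise other than a random rigid rotation almost surely mixes every nonzero bounded vorticity. The enstrophy is conserved, the kinetic energy tends to zero at least algebraically, and all positive Sobolev norms diverge. Five Brownian motions suffice. The same holds on the torus for a class of smooth isotropic noises with finite range of dependence. The decay is uniform in viscosity, and it is exponential when the noise is strong compared with the vorticity. The proof combines an exact sign property of the It\^o correction to the energy with a control argument of polynomial cost.
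\end{abstract}

\section{Introduction}

On a closed surface, the incompressible Euler equations can be written for the vorticity as
\[
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp(-\Delta)^{-1}\omega .
\]
Bounded solutions are global and unique by Yudovich's theory \cite{Y63}, but little is known about them as $t\to\infty$. Yudovich conjectured that the vorticity gradient generically grows without bound \cite{Y00}, and \v Sver\'ak conjectured that generic orbits are not precompact in $L^2$; see the survey \cite{DE}. Such behaviour has been established in particular configurations, for instance by Kiselev and \v Sver\'ak \cite{KS} and by Bedrossian and Masmoudi \cite{BM}.

Much more is known for a \emph{passive} scalar in a smooth random flow. Exponential mixing was proved by Dolgopyat, Kaloshin and Koralov \cite{DKK} and by Gess and Yaroslavtsev \cite{GY} for white-in-time velocities, and by Bedrossian, Blumenthal and Punshon-Smith \cite{BBP} for stochastic Navier--Stokes velocities. Coti Zelati, Drivas and Gvalani \cite{CDG} and Luo, Tang and Zhao \cite{LTZ} gave direct proofs through negative Sobolev norms. In these results the velocity does not depend on the scalar.

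Here we consider the vorticity itself, transported by its own velocity and by a random one:
\begin{equation}\label{eq:main}
\mathrm d\omega+u\cdot\nabla\omega\dd t+\sum_k\sigma_k\cdot\nabla\omega\circ\mathrm dW_k=\nu\Delta\omega\dd t,
\qquad u=\nabla^\perp(-\Delta)^{-1}\omega .
\end{equation}
The surface is $\Sp^2$ or $\T^2$, the fields $\sigma_k$ are smooth and divergence-free, and $0\le\nu\le1$. The main case is $\nu=0$, for which Brze\'zniak, Flandoli and Maurelli \cite{BFM} extended Yudovich's theorem on $\T^2$. The question is whether a fixed smooth noise mixes the vorticity. For weak noise this is not a perturbation of the passive problem, because $u$ reacts to the noise and may be much larger than it.

\subsection{Aims and contributions of this work}

Three groups of results are close to this question. Flandoli, Galeati and Luo \cite{FGL1,FGL2} showed that solutions approach the deterministic Navier--Stokes flow as the noise moves to high frequencies. This gives approximate mixing, with a noise that depends on the desired accuracy. Luo, Tang and Zhao \cite{LTZ} applied their linear estimates to obtain mixing for a regularized Euler equation. Finally, Coghi and Maurelli \cite{CM} discovered that \emph{rough} Kraichnan noise acts on the energy like a fractional viscosity; see also \cite{BG,GLP,LT}. In that regime the enstrophy can be dissipated too \cite{GLP}, and the effect disappears for smooth noise. We know of no earlier result on the long-time limit of \eqref{eq:main} with $\nu=0$ for a fixed smooth noise and general data.

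Our starting point is the coercivity estimate that Chaudhary, Koley and Prohl \cite{CKP} proved in order to analyse a numerical scheme with rough noise. They write the It\^o correction to the energy as a Fourier multiplier and compare it with a continuum \emph{defect}. An angular average then shows that noise modes above the frequency of the vorticity remove energy, while modes below it contribute exactly zero. The second fact is related to an observation of Kraichnan \cite{Kr} on the straining of isotropic eddies.

Our first contribution is an exact form of this sign property for smooth noise (Theorem~\ref{thm:coercivity}). The estimate of \cite{CKP} contains an error $C\|\omega\|_{H^{-1}}^2$, which for smooth noise is larger than the defect itself. We remove the error on the torus by Poisson summation, and we compute the defect in closed form on the sphere. As a result the kinetic energy is a supermartingale, whatever the size of the vorticity.

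Our second contribution is the mixing theorem (Theorem~\ref{thm:main}). Every solution with $|\omega|\le M$ satisfies
\begin{equation}\label{eq:introrate}
\E\|u_t\|_{L^2}^2\le CM^2(1+t)^{-c/(1+M)},
\end{equation}
where $c,C>0$ depend only on the noise, and algebraic decay also holds almost surely. This does not follow from the sign property alone: for a noise with finitely many modes, the defect vanishes at all high frequencies. We show in addition that, from any state, the noise brings the energy below $\eta$ with a probability that is polynomial in $\eta$. Consequently the analogues for \eqref{eq:main} of the conjectures of Yudovich and \v Sver\'ak hold almost surely for \emph{every} nonzero bounded datum. We also obtain mixing of tracers and enhanced dissipation for $\nu>0$.

Section~\ref{sec:setup} introduces the noises and the solutions. Section~\ref{sec:coercivity} proves the coercivity estimate, Section~\ref{sec:energy} the energy estimates, and Section~\ref{sec:mixing} the mixing theorem. Two commutator bounds are collected in the appendix.

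\section{Mathematical setup}\label{sec:setup}

\subsection{Functional setting}

Let $\Sigma$ be the unit sphere $\Sp^2\subset\R^3$ or the torus $\T^2=(\R/2\pi\Z)^2$, with area normalized to one. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the product and norm of $L^2(\Sigma)$, and $S_t=e^{t\Delta}$. Negative powers of $-\Delta$ are zero on constants. For $f$ of mean zero, put $\|f\|_s=\|(-\Delta)^{s/2}f\|$ and
\[
\cE(f)=\|f\|_{-1}^2,\qquad \cQ(f)=\|f\|_{-1/2}^2 .
\]
Then $\cE(\omega)=\|u\|^2$, and
\begin{equation}\label{eq:norms}
\cE(f)\le\cQ(f)\le\|f\|\,\cE(f)^{1/2}\le\|f\|^2 .
\end{equation}
On $\Sp^2$, a \emph{mode} is an integer $n\ge1$, $\Pi_n$ is the projection on spherical harmonics of degree $n$, and $\mu_n=n(n+1)$. On $\T^2$, a mode is a vector $n\in\Z^2\setminus\{0\}$, $\Pi_n$ is the projection on $e^{in\cdot x}$, and $\mu_n=|n|^2$.

Vector fields are identified with first-order operators, so divergence-free fields are skew-adjoint. Let $R_i=\partial_i$, $i=1,2$, on $\T^2$, and $R_i=(e_i\times x)\cdot\nabla$, $i=1,2,3$, on $\Sp^2$. These fields commute with $\Delta=\sum_iR_i^2$. Every vector field satisfies $b=\sum_ib^iR_i$ with $b^i=b\cdot R_i$.

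\subsection{Admissible noises}

\begin{definition}[Admissible noise]\label{def:noise}
A family $(\sigma_k)$ is admissible in either of the following cases.
\begin{enumerate}[label=\textup{(\alph*)}]
\item On $\Sp^2$, it consists of the fields
\[
\sqrt{q_\ell/(2\ell+1)}\;x\times\nabla Y_{\ell j}(x),\qquad \ell\ge1,\ |j|\le\ell .
\]
Here $(Y_{\ell j})_j$ is a real orthonormal basis of the harmonics of degree $\ell$, the numbers $q_\ell\ge0$ decrease faster than any power, and $q_\ell>0$ for some $\ell\ge2$.
\item On $\T^2$, it consists of the fields
\[
\varepsilon\sqrt{A(m/N)}\,m^\perp\cos(m\cdot x),\qquad
\varepsilon\sqrt{A(m/N)}\,m^\perp\sin(m\cdot x),\qquad m\in\Z^2\setminus\{0\}.
\]
Here $\varepsilon>0$ is arbitrary, $A(\xi)=\int\check A(x)e^{-i\xi\cdot x}\dd x$ is a positive radial Schwartz function with $\check A$ supported in the unit disc,
\begin{equation}\label{eq:moderate}
A(\xi+\zeta)\le C_0\,e^{|\zeta|^{1/2}}A(\xi)\qquad(\xi,\zeta\in\R^2),
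\end{equation}
and $N\ge N_0(C_0)$, the threshold of Lemma~\ref{lem:torus}.
\end{enumerate}
\end{definition}

Case (a) contains every smooth isotropic incompressible noise on the sphere except the rigid rotations. If only $q_2$ is nonzero, there are five fields. In case (b), the covariance of the stream function is the periodization of a radial function supported in a disc of radius $1/N$. An example is $A=\varphi^2*e^{-|\cdot|^{1/2}}$, where $\varphi\ne0$ is a real radial Schwartz function with $\check\varphi$ supported in the disc of radius $1/2$.

Both classes are invariant under multiplication of the noise by a positive constant. In both, $\sum_k\|\sigma_k\|_{C^j}^2<\infty$ for every $j$. We enumerate the fields by $k\ge1$ and write $X_k=\sigma_k\cdot\nabla$.

\subsection{Bounded solutions}

\begin{definition}[$M$-solution]\label{def:sol}
Let $(W_k)$ be independent Brownian motions on a filtered probability space $(\Omega,\cF,(\cF_t),\PP)$. An $M$-solution of \eqref{eq:main} is an adapted process $(\omega_t)_{t\ge0}$, weakly continuous in $L^2$, with mean zero and $\|\omega_t\|_{L^\infty}\le M$ for all $t$, such that
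\[
\mathrm d\omega+u\cdot\nabla\omega\dd t+\sum_kX_k\omega\dd W_k=\Big(\frac12\sum_kX_k^2+\nu\Delta\Big)\omega\dd t
\]
in the sense of distributions. The initial value may be random.
\end{definition}

\begin{remark}[Existence]
For $\nu=0$ on $\T^2$, each bounded datum has a unique solution, with $M=\|\omega_0\|_{L^\infty}$ \cite{BFM}. In the other cases solutions come from the usual construction: one truncates the Biot--Savart law spectrally, uses the maximum principle, and passes to a limit in law in $C([0,\infty);H^{-1})$. Our proofs use neither this construction nor uniqueness. They apply to every $M$-solution.
\end{remark}

\section{Coercivity estimate}\label{sec:coercivity}

\subsection{The noise quadratic form and its defect}

For a symmetric operator $K$, the noise contributes the drift $\langle\omega,(\cL K)\omega\rangle$ to $\langle\omega,K\omega\rangle$, where
\[
\cL K=\frac12\sum_k[X_k,[X_k,K]];
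\]
see Lemma~\ref{lem:ito}. Let $K=\sum_nw(n)\Pi_n$ with $w$ bounded. A rotation of $\Sp^2$, or a translation of $\T^2$, acts on the family $(\sigma_k)$ by an orthogonal matrix. Hence $\cL K$ commutes with these symmetries, and by Schur's lemma it is again a multiplier. Testing it on a unit vector $Y$ in the range of $\Pi_n$ gives its symbol:
\begin{equation}\label{eq:jump}
\cL w(n)=\sum_{n'}\Lambda(n,n')\big(w(n')-w(n)\big),\qquad
\Lambda(n,n')=\sum_k\|\Pi_{n'}X_kY\|^2\ge0 .
\end{equation}
By the same symmetry, $\Lambda(n,n')$ does not depend on $Y$. Also $\sum_{n'}\Lambda(n,n')<\infty$.

\begin{definition}[Defect and stretching rate]
For each mode $n$, let
\[
\delta(n)=\sum_{n'}\Lambda(n,n')\Big(\frac1{\mu_n}-\frac1{\mu_{n'}}\Big),\qquad
\Gamma(n)=\sum_{n'}\Lambda(n,n')\Big(1-\sqrt{\mu_n/\mu_{n'}}\Big)^2 .
\]
\end{definition}

On the torus, $\delta$ is, up to normalization, the symbol studied in \cite[Section~4]{CKP}.

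\subsection{Positivity of the defect on the sphere}

\begin{lemma}\label{lem:sphere}
For an admissible noise on $\Sp^2$,
\begin{equation}\label{eq:spheredefect}
\delta(n)=\frac12\sum_{\ell}q_\ell\,(\mu_\ell-\mu_n)_+\ge0,\qquad\text{and}\qquad\inf_n\Gamma(n)>0 .
\end{equation}
\end{lemma}

\begin{proof}
The rates $\Lambda$ are linear in $(q_\ell)$ with nonnegative coefficients. It therefore suffices to treat one degree $\ell$ with $q_\ell=1$, assuming $\ell\ge2$ for the claim about $\Gamma$. Let $P_n$ be the Legendre polynomials, so that $P_n(1)=1$ and $P_n'(1)=\mu_n/2$.

\step{Step 1: the two-point operator.}
This is the classical generator of the two-point motion of an isotropic flow, cf.\ \cite{Ra}. Suppose that $K$ has kernel $F(z)$, where $z=x\cdot y$ and $F$ is a polynomial. Then $\cL K$ has kernel $\frac12\sum_k(X_k^x+X_k^y)^2F$, which is again a function of $z$.

Put $v=x\times y$. This vector is tangent to the sphere at both $x$ and $y$, and $|v|^2=1-z^2$. For $X=(x\times\nabla Y)\cdot\nabla$ we have
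\[
(X^x+X^y)z=v\cdot\nabla Y(y)-v\cdot\nabla Y(x).
\]
Differentiate the addition formula $\sum_jY_{\ell j}(x)Y_{\ell j}(y)=(2\ell+1)P_\ell(z)$ once in each variable, in the direction $v$. Since $v\cdot x=v\cdot y=0$, the result is $(2\ell+1)P_\ell'(z)|v|^2$. At coinciding points it is $(2\ell+1)P_\ell'(1)|v|^2$. Hence
\[
a(z):=\frac12\sum_k\big((X_k^x+X_k^y)z\big)^2=(1-z^2)\big(P_\ell'(1)-P_\ell'(z)\big).
\]
The fields $X_k^x+X_k^y$ are divergence-free on $\Sp^2\times\Sp^2$, and $z$ is uniformly distributed on $[-1,1]$. Integrating by parts against a second function of $z$ shows that $\cL K$ has kernel $(aF')'$.

The projection $\Pi_{n'}$ has kernel $(2n'+1)P_{n'}$, and a kernel $F$ has symbol $\frac12\int_{-1}^1FP_n\dd z$. Apply \eqref{eq:jump} to $K=\Pi_{n'}$ and use the symmetry of $F\mapsto(aF')'$. This identifies the Legendre coefficients of $(aP_n')'$, a polynomial of mean zero:
\begin{equation}\label{eq:legendre}
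(aP_n')'=\sum_{n'}\Lambda(n,n')(P_{n'}-P_n).
\end{equation}

\step{Step 2: the defect.}
Let $G(z)=-\log(1-z)$. For $n\ge1$ we have $\int_{-1}^1(1+z)P_n'\dd z=2$. Together with $\mu_nP_n=-((1-z^2)P_n')'$, this gives $\frac12\int_{-1}^1GP_n\dd z=1/\mu_n$. Testing \eqref{eq:legendre} with $G$, we obtain
\[
\delta(n)=\frac12\int_{-1}^1aG'P_n'\dd z
=\frac12\Big(\mu_\ell-\int_{-1}^1(1+z)P_\ell'P_n'\dd z\Big).
\]
If $n\le\ell$, then $((1+z)P_n')'$ has degree less than $\ell$ and is orthogonal to $P_\ell$. After an integration by parts, the last integral therefore equals the boundary term $2P_n'(1)=\mu_n$. By symmetry it equals $\mu_\ell$ if $n\ge\ell$. This is the formula for $\delta$.

\step{Step 3: the stretching rate.}
Let $p_n$ be the leading coefficient of $P_n$. Then $p_{n+1}/p_n=(2n+1)/(n+1)<2$. Comparing leading coefficients in \eqref{eq:legendre} gives, for $\ell\ge2$,
\[
\Lambda(n,n+\ell-1)=\ell p_\ell\,n(n+\ell)\,\frac{p_n}{p_{n+\ell-1}}\ge c_\ell\,n^2 .
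\]
Moreover $1-\sqrt{\mu_n/\mu_{n+\ell-1}}\ge1-\sqrt{n/(n+2)}\ge1/(n+2)$. Thus $\Gamma(n)\ge c_\ell/9$.
\end{proof}

\subsection{Positivity of the defect on the torus}

\begin{lemma}\label{lem:torus}
There is $N_0=N_0(C_0)\ge1$ such that, for $N\ge N_0$, the noise in Definition~\ref{def:noise}\textup{(b)} satisfies $\delta(n)>0$ for every $n$ and $\inf_n\Gamma(n)>0$.
\end{lemma}

\begin{proof}
We may take $\varepsilon=1$. Expanding sines and cosines gives $\Lambda(n,n+m)=A(m/N)(m^\perp\cdot n)^2$. Hence
\[
\delta(n)=\sum_{m\in\Z^2}F(m),\qquad
F(m)=A(m/N)(m^\perp\cdot n)^2\Big(\frac1{|n|^2}-\frac1{|n+m|^2}\Big),
\]
with $F(-n)=0$. Write $\xi=n/N$. In Steps 1 and 2, constants depend only on $C_0$.

\step{Step 1: the continuum defect.}
We use the angular average from \cite[Lemma~4.2]{CKP}. For $0\le t<1$,
\[
\frac1{1+2t\cos\phi+t^2}=\frac1{1-t^2}\Big(1+2\sum_{j\ge1}(-t)^j\cos j\phi\Big),
\quad\text{so}\quad
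\frac1{2\pi}\int_0^{2\pi}\frac{\sin^2\phi\dd\phi}{1+2t\cos\phi+t^2}=\frac12 .
\]
Thus the average of $(m^\perp\cdot n)^2/|n+m|^2$ over the circle $|m|=r$ is $\frac12\min(r,|n|)^2$. Since $A$ is radial,
\[
\int_{\R^2}F\dd m=\frac{N^4}2\int_{\R^2}A(\zeta)\big(|\zeta|^2-|\xi|^2\big)_+\dd\zeta .
\]
On the annulus $|\xi|+1\le|\zeta|\le|\xi|+2$ we have $A(\zeta)\ge cA(\xi)$, by \eqref{eq:moderate} and radial symmetry. There $|\zeta|^2-|\xi|^2\ge1+2|\xi|$, and the annulus has area $\pi(3+2|\xi|)$. Therefore
\begin{equation}\label{eq:cont}
\int_{\R^2}F\dd m\ge cN^4(1+|\xi|^2)A(\xi).
\end{equation}

\step{Step 2: the lattice error.}
Let $\chi$ be the Fourier transform of a radial Gevrey function of order $3/2$ with integral one and support in the unit disc. Then $\chi(0)=1$ and $|\chi(k)|\le Ce^{-c|k|^{2/3}}$. Since $\chi$ is an entire function of $k_1^2+k_2^2$, the quotient $(1-\chi(k))/|k|^2$ is entire of exponential type one. It is bounded on $\R^2$ together with its derivatives. By the Paley--Wiener theorem, its inverse Fourier transform is supported in the unit disc.

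Write $F=F_1-F_2$, where
\[
F_2(m)=A(m/N)\,\frac{(m^\perp\cdot n)^2}{|n+m|^2}\,\chi(n+m),\qquad F_2(-n)=0 .
\]
Then $F_1$ is a Schwartz function, and $\check F_1$ is supported in the disc of radius $1+1/N<2\pi$. Poisson summation gives $\sum_mF_1(m)=\int F_1\dd m$ exactly.

Next, $|m^\perp\cdot n|=|(n+m)^\perp\cdot n|\le|n+m||n|$. With $k=n+m$, condition \eqref{eq:moderate} yields
\[
|F_2(m)|\le C_0|n|^2A(\xi)\,e^{|k|^{1/2}}|\chi(k)| .
\]
The right side is summable and integrable in $k$. Consequently
\[
\Big|\delta(n)-\int_{\R^2}F\dd m\Big|\le CN^2|\xi|^2A(\xi).
\]
By \eqref{eq:cont}, $\delta(n)>0$ for all $n$ once $N^2>C/c$.

\step{Step 3: the stretching rate.}
Among the eight vectors $m$ with $|m|_\infty=1$, one makes an angle between $\pi/8$ and $3\pi/8$ with $n$. For this $m$ we have $\Lambda(n,n+m)\ge c|n|^2$ and $|n+m|\ge|n|+\cos(3\pi/8)$, with $c>0$ independent of $n$. Hence $1-|n|/|n+m|\ge c/|n|$, and this single term bounds $\Gamma(n)$ from below.
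\end{proof}

The two lemmas give the main estimate of this section.

\begin{theorem}[Coercivity estimate]\label{thm:coercivity}
For an admissible noise, let $c_1=\frac12\inf_n\Gamma(n)>0$. Every $f\in L^2$ of mean zero satisfies
\begin{align}
\big\langle f,\cL\big((-\Delta)^{-1}\big)f\big\rangle&=-\sum_n\delta(n)\|\Pi_nf\|^2\le0,\label{eq:coer1}\\
\big\langle f,\cL\big((-\Delta)^{-1/2}\big)f\big\rangle&\le-c_1\cQ(f).\label{eq:coer2}
\end{align}
\end{theorem}

\begin{proof}
Both operators are bounded on $L^2$ by Lemma~\ref{lem:pdo}, so it suffices to compare symbols. The first claim follows from Lemmas~\ref{lem:sphere} and~\ref{lem:torus}. For the second, let $h(n)=\mu_n^{-1/2}$ and insert
\[
h(n')^2-h(n)^2=2h(n)\big(h(n')-h(n)\big)+\big(h(n')-h(n)\big)^2
\]
in \eqref{eq:jump}. This gives $-\delta=2h\,\cL h+h^2\Gamma$. Since $\delta\ge0$, we get $\cL h\le-\frac12\Gamma h\le-c_1h$.
\end{proof}

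\begin{remark}[Roles of the two estimates]
The Euler nonlinearity conserves $\cE$, but \eqref{eq:coer1} has no spectral gap. For the five-field noise, \eqref{eq:spheredefect} even gives $\delta(n)=0$ for all $n\ge2$. Estimate \eqref{eq:coer2} has a gap, but the nonlinearity does not conserve $\cQ$. We shall use \eqref{eq:coer2} to reach a well-mixed state and \eqref{eq:coer1} to remain there.
\end{remark}

\section{Uniform energy estimates}\label{sec:energy}

We shall need to change coordinates, so we consider the more general equation
\begin{equation}\label{eq:general}
\mathrm df+b\cdot\nabla f\dd t+\sum_kY_kf\dd W_k=\Big(\frac12\sum_kY_k^2+\nu\sum_iZ_i^2\Big)f\dd t .
\end{equation}
The process $f$ is adapted, weakly continuous in $L^2$, uniformly bounded and of mean zero. The fields $b$, $Y_k$, $Z_i$ are progressively measurable and divergence-free, and $b$ is uniformly bounded in $L^2$. For every $j$ there is a deterministic $B_j$ such that
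\begin{equation}\label{eq:fields}
\sum_k\|Y_k\|_{C^j}^2+\sum_i\|Z_i\|_{C^j}^2\le B_j .
\end{equation}
An $M$-solution corresponds to $b=u$, $Y_k=X_k$ and $Z_i=R_i$.

\begin{lemma}[Quadratic It\^o formula]\label{lem:ito}
If $K$ is symmetric with a smooth kernel, then
\begin{align*}
\mathrm d\langle f,Kf\rangle={}&\Big(2\langle f,b\cdot\nabla Kf\rangle+\frac12\sum_k\langle f,[Y_k,[Y_k,K]]f\rangle+2\nu\sum_i\langle Kf,Z_i^2f\rangle\Big)\dd t\\
&+\sum_k\langle f,[Y_k,K]f\rangle\dd W_k ,
\end{align*}
and the stochastic integral is a martingale.
\end{lemma}

\begin{proof}
The process $f$ is an It\^o process in $H^{-2}$ with bounded coefficients, and $\langle f,Kf\rangle$ is a continuous quadratic form on that space. Apply It\^o's formula. For skew-adjoint $Y$ one has $-2\langle Kf,Yf\rangle=\langle f,[Y,K]f\rangle$ and
\begin{equation}\label{eq:double}
\langle Kf,Y^2f\rangle+\langle Yf,KYf\rangle=\tfrac12\langle f,[Y,[Y,K]]f\rangle .
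\end{equation}
These identities give the stated form.
\end{proof}

\begin{theorem}[Energy and enstrophy]\label{thm:energy}
Let the noise be admissible, and let $\omega$ be an $M$-solution with $\psi=(-\Delta)^{-1}\omega$. Then
\begin{equation}\label{eq:energy}
\mathrm d\cE(\omega)=-\Big(\sum_n\delta(n)\|\Pi_n\omega\|^2+2\nu\|\omega\|^2\Big)\dd t+2\sum_k\langle\omega,X_k\psi\rangle\dd W_k .
\end{equation}
In particular, $\cE(\omega_t)$ is a bounded continuous supermartingale. Moreover, almost surely,
\begin{equation}\label{eq:enstrophy}
\|\omega_t\|^2+2\nu\int_0^t\|\nabla\omega_s\|^2\dd s=\|\omega_0\|^2\qquad\text{for all }t\ge0,
\end{equation}
where the integral term is omitted if $\nu=0$.
\end{theorem}

\begin{proof}
\textbf{Step 1: energy.}
Apply Lemma~\ref{lem:ito} with $K=(-\Delta)^{-1}S_\eta$ and let $\eta\downarrow0$. The nonlinear term tends boundedly to $2\langle\omega,u\cdot\nabla\psi\rangle$, which vanishes because $u=\nabla^\perp\psi$. The symbols of $\cL K$ are uniformly bounded by Lemma~\ref{lem:pdo}, and they converge pointwise to $-\delta$ by \eqref{eq:jump}. The viscous term tends boundedly to $-2\nu\|\omega\|^2$. The martingale coefficients converge and are bounded by $2M^2\|\sigma_k\|_{L^\infty}$. Dominated convergence gives \eqref{eq:energy}.

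\step{Step 2: enstrophy.}
Now take $K=S_{2\eta}$. By \eqref{eq:flux1} and $1-e^{-\eta\mu}\le\eta\mu$, the nonlinear term is at most
\[
CM\sqrt\eta\,\|\nabla S_\eta\omega\|\,\|u\|_{H^1}
\]
in absolute value. This tends boundedly to zero, since $\omega\in L^2$. By Lemma~\ref{lem:pdo}, the operators $[X_k,K]$ and $[X_k,[X_k,K]]$ have $L^2$ norms at most $C\|\sigma_k\|_{C^j}$ and $C\|\sigma_k\|^2_{C^j}$. They tend to zero on smooth functions, hence strongly on $L^2$. So both noise terms tend to zero in probability, locally uniformly in time. The viscous term is $-2\nu\|\nabla S_\eta\omega\|^2$, and monotone convergence gives \eqref{eq:enstrophy}.
\end{proof}

\begin{proposition}[Estimate in $H^{-1/2}$]\label{prop:Q}
Let $f$ solve \eqref{eq:general}, with $b$ uniformly bounded in $H^{1/2}$. For $s\le t$,
\[
\E\big[\cQ(f_t)\,\big|\,\cF_s\big]\le\cQ(f_s)+\E\Big[\int_s^t\Big(C_\Sigma\|f\|_{L^\infty}\|b\|_{H^{1/2}}\cQ(f)^{1/2}+\gamma\cQ(f)\Big)\dd r\,\Big|\,\cF_s\Big].
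\]
Here $C_\Sigma$ depends only on $\Sigma$, and $\gamma$ only on $\Sigma$ and the bounds \eqref{eq:fields}. If $Y_k=X_k$ is an admissible noise and $Z_i=R_i$, one may take $\gamma=-c_1$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:ito} with the operators $K_\eta\ge0$ of \eqref{eq:Keta}, which increase to $(-\Delta)^{-1/2}$ as $\eta\downarrow0$. The term containing $b$ is estimated by \eqref{eq:flux2}. By Lemma~\ref{lem:pdo}, the double commutators contribute at most $C\cQ(f)$, uniformly in $\eta$. So does the viscous term, because \eqref{eq:double} and $K_\eta\ge0$ give
\[
2\langle K_\eta f,Z_i^2f\rangle\le\langle f,[Z_i,[Z_i,K_\eta]]f\rangle .
\]
Take conditional expectations and let $\eta\downarrow0$.

In the special case, the viscous term is nonpositive. The symbols of $\cL K_\eta$ converge boundedly to that of $\cL((-\Delta)^{-1/2})$, so \eqref{eq:coer2} applies in the limit.
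\end{proof}

\section{Mixing of the vorticity}\label{sec:mixing}

The following theorem is the main result of the paper.

\begin{theorem}[Mixing]\label{thm:main}
Fix an admissible noise on $\Sp^2$ or $\T^2$. There are $c,C>0$, depending only on the noise, such that the following holds for all $M>0$, all $\nu\in[0,1]$ and every $M$-solution.
\begin{enumerate}[label=\textup{(\roman*)}]
\item With $\beta=c/(1+M)$,
\begin{equation}\label{eq:rate}
\E\,\cE(\omega_t)\le CM^2(1+t)^{-\beta}\qquad(t\ge0).
\end{equation}
For every $0<\beta'<\beta$, almost surely $\sup_{t\ge0}t^{\beta'}\cE(\omega_t)<\infty$.
\item There is $\kappa_\Sigma>0$, depending only on $\Sigma$, with the following property. If $M\le\kappa_\Sigma c_1$, then $\E\,\cE(\omega_t)\le M^2e^{-c_1t/2}$, and almost surely $\sup_{t\ge0}e^{c_1t/2}\cE(\omega_t)<\infty$.
\end{enumerate}
\end{theorem}

Multiplying the noise by $\lambda$ multiplies $c_1$ by $\lambda^2$. Thus (ii) covers any given $M$ when the noise is strong enough, while (i) has no restriction. The proof occupies the next three subsections.

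\subsection{Contraction by a single noise mode}

Let $U_r^k=e^{-rX_k}$ denote transport by the flow of $\sigma_k$ for time $r$.

\begin{lemma}\label{lem:contract}
There are $k_0\ge1$ and $\rho,\theta\in(0,1)$, depending only on the noise, such that every $f\in L^2$ of mean zero satisfies
\[
\min_{k\le k_0,\ \pm}\cQ(U^k_{\pm\rho}f)\le\theta\,\cQ(f).
\]
\end{lemma}

\begin{proof}
By density we may assume that $f$ is smooth. Let $K=(-\Delta)^{-1/2}$ and $\phi_k(r)=\cQ(U_r^kf)$. With $\ad_XK=[X,K]$, the derivatives are
\[
\phi_k^{(p)}(r)=\big\langle U_r^kf,(\ad_{X_k}^pK)\,U_r^kf\big\rangle .
\]
Estimate \eqref{eq:coer2} says that $\sum_k\phi_k''(0)\le-2c_1\cQ(f)$. By Lemma~\ref{lem:pdo}, there is $k_0$, independent of $f$, such that $\sum_{k>k_0}|\phi_k''(0)|\le c_1\cQ(f)$.

Smooth diffeomorphisms act boundedly on $H^{-1/2}$. The same lemma therefore gives $|\phi_k'''(r)|\le C\cQ(f)$ for $k\le k_0$ and $|r|\le1$. By Taylor's formula,
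\[
\frac1{2k_0}\sum_{k\le k_0}\big(\phi_k(\rho)+\phi_k(-\rho)\big)\le\Big(1-\frac{c_1\rho^2}{2k_0}+C\rho^3\Big)\cQ(f).
\]
For small $\rho$ the factor lies in $(0,1)$, and a minimum is at most an average.
\end{proof}

\subsection{The probability of reaching a well-mixed state}

The contraction in Lemma~\ref{lem:contract} is the same at every frequency. If the Brownian motions perform it quickly enough, the nonlinearity has no time to undo it. Each repetition then costs a fixed factor in probability.

\begin{proposition}[Polynomial cost]\label{prop:cost}
There are $C_1,C_2\ge1$, depending only on the noise, such that the following holds with
\[
\tau=\frac{\log(1/\theta)}{2C_1(1+M)} .
\]
For every $M$-solution, every $t\ge0$ and every integer $J\ge1$, almost surely
\[
\PP\big(\cE(\omega_{t+J\tau})\le2M^2\theta^{J/2}\,\big|\,\cF_t\big)\ge p_J:=\tfrac14e^{-C_2(1+M)J}.
\]
\end{proposition}

\begin{proof}
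If $B\in\cF_t$ has positive probability, then $\omega_{t+\cdot}$ is an $M$-solution under $\PP(\cdot\,|\,B)$, for the shifted filtration and Brownian motions. It therefore suffices to prove the unconditional bound for $t=0$. For now let $\tau>0$ be arbitrary, and put $t_j=j\tau$.

\step{Step 1: change of measure.}
For $0\le j<J$, let $(k_j,s_j)\in\{1,\dots,k_0\}\times\{\pm1\}$ be the first pair, in a fixed order, such that
\begin{equation}\label{eq:choice}
\cQ\big(U^{k_j}_{s_j\rho}\omega_{t_j}\big)\le\theta\,\cQ(\omega_{t_j}).
\end{equation}
This pair exists by Lemma~\ref{lem:contract} and is $\cF_{t_j}$-measurable. On $[t_j,t_{j+1})$, set $h_{k_j}=s_j\rho/\tau$ and $h_k=0$ for $k\ne k_j$. The control is bounded, and $\int_0^{t_J}\sum_kh_k^2\dd t=J\rho^2/\tau$. Define
\[
D=\exp\Big(\sum_k\int_0^{t_J}h_k\dd W_k-\frac{J\rho^2}{2\tau}\Big),\qquad\widetilde\PP=D\,\PP .
\]
Then $\E D^2=e^{J\rho^2/\tau}$. By Girsanov's theorem, the processes $\widetilde W_k=W_k-\int_0^\cdot h_k\dd t$ are independent Brownian motions under $\widetilde\PP$ on $[0,t_J]$. On $[t_j,t_{j+1}]$, the process $\omega$ solves the equation driven by $\widetilde W$, with $u$ replaced by $u+(s_j\rho/\tau)\sigma_{k_j}$.

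\step{Step 2: removal of the control.}
On this interval put
\[
V_t=U^{k_j}_{s_j\rho(t_{j+1}-t)/\tau},\qquad f_t=V_t\omega_t .
\]
Then $f_{t_j}=U^{k_j}_{s_j\rho}\omega_{t_j}$ and $f_{t_{j+1}}=\omega_{t_{j+1}}$. On each of the finitely many $\cF_{t_j}$-events on which $(k_j,s_j)$ is constant, we test the equation for $\omega$ with $V_t^{-1}\varphi$, where $\varphi$ is smooth. Since $\partial_tV_t=(s_j\rho/\tau)X_{k_j}V_t$, the control cancels. Thus $f$ solves \eqref{eq:general}, driven by $\widetilde W$, with
\[
b\cdot\nabla=V_t(u\cdot\nabla)V_t^{-1},\qquad Y_k=V_tX_kV_t^{-1},\qquad Z_i=V_tR_iV_t^{-1}.
\]
These fields are push-forwards under the flow of one of $\sigma_1,\dots,\sigma_{k_0}$, run for a time at most $\rho$. Such maps preserve area and are bounded in every $C^j$, together with their inverses, independently of $\tau$. Hence the fields are divergence-free, \eqref{eq:fields} holds, and
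\[
\|f_t\|_{L^\infty}\le M,\qquad
\|b_t\|_{H^{1/2}}\le C\|u_t\|_{H^{1/2}}\le C\cQ(\omega_t)^{1/2}\le C\cQ(f_t)^{1/2}.
\]
All constants here depend only on the noise.

\step{Step 3: contraction under the new measure.}
Proposition~\ref{prop:Q}, Gronwall's lemma and \eqref{eq:choice} give
\[
\widetilde\E\,\cQ(\omega_{t_{j+1}})\le e^{C_1(1+M)\tau}\,\widetilde\E\,\cQ(f_{t_j})\le e^{C_1(1+M)\tau}\,\theta\,\widetilde\E\,\cQ(\omega_{t_j}),
\]
with $C_1\ge1$ independent of $\tau$, $M$ and $\nu$. For the stated choice of $\tau$, the factor on the right is $\theta^{1/2}$. By iteration and \eqref{eq:norms},
\[
\widetilde\E\,\cE(\omega_{t_J})\le\widetilde\E\,\cQ(\omega_{t_J})\le M^2\theta^{J/2}.
\]

\step{Step 4: return to the original measure.}
Let $B=\{\cE(\omega_{t_J})\le2M^2\theta^{J/2}\}$. The Markov and Cauchy--Schwarz inequalities give
\[
\tfrac14\le\widetilde\PP(B)^2\le\PP(B)\,\E D^2=\PP(B)\,e^{J\rho^2/\tau}.
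\]
Since $\rho^2/\tau\le C_2(1+M)$ for a suitable $C_2$, the claim follows.
\end{proof}

\subsection{Conclusion}

We now combine recurrence with a supermartingale bound, as in the classical theory of stochastic stability \cite{Kh}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Step 1: decay in mean.}
Fix $J\ge1$. Let $T$ be the first of the times $J\tau,2J\tau,\dots$ at which $\cE(\omega)\le2M^2\theta^{J/2}$. Proposition~\ref{prop:cost} gives
\[
\PP(T>t)\le(1-p_J)^{\lfloor t/(J\tau)\rfloor}.
\]
By Theorem~\ref{thm:energy} and optional stopping,
\[
\E\big[\cE(\omega_t)\mathbf 1_{T\le t}\big]\le\E\big[\cE(\omega_T)\mathbf 1_{T\le t}\big]\le2M^2\theta^{J/2}.
\]
Since always $\cE(\omega_t)\le M^2$, we obtain
\begin{equation}\label{eq:two}
\E\,\cE(\omega_t)\le2M^2\theta^{J/2}+M^2\exp\big(-p_J\lfloor t/(J\tau)\rfloor\big).
\end{equation}
We may enlarge $C_2$ so that $C_2\ge\log(1/\theta)$. For $t\ge1$, choose
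\[
J=\Big\lfloor\frac{\log t}{2C_2(1+M)}\Big\rfloor,\qquad
\beta=\frac{\log(1/\theta)}{4C_2(1+M)}\le1 .
\]
Then $\theta^{J/2}\le\theta^{-1/2}t^{-\beta}$. If $J=0$ or $t\le1$, then \eqref{eq:rate} follows from $\cE\le M^2$. Otherwise $p_J\ge\frac14t^{-1/2}$ and $J\tau\le C\log t$. The last term in \eqref{eq:two} is then at most $CM^2e^{-c\sqrt t/\log t}\le CM^2/t$. This proves \eqref{eq:rate}.

\step{Step 2: almost sure decay.}
The maximal inequality for nonnegative supermartingales gives
\[
\PP\Big(\sup_{t\ge2^i}\cE(\omega_t)>2^{-i\beta'}\Big)\le CM^2\,2^{-i(\beta-\beta')}.
\]
The right side is summable in $i$, and the Borel--Cantelli lemma completes (i).

\step{Step 3: the exponential regime.}
Apply Proposition~\ref{prop:Q} with $f=\omega$, $b=u$ and $\gamma=-c_1$. Since $\|u\|_{H^{1/2}}\le C\cQ(\omega)^{1/2}$, the integrand is at most $(C_\Sigma'M-c_1)\cQ(\omega)$, where $C_\Sigma'$ depends only on $\Sigma$. Let $\kappa_\Sigma=1/(2C_\Sigma')$. If $M\le\kappa_\Sigma c_1$, it follows that $e^{c_1t/2}\cQ(\omega_t)$ is a nonnegative continuous supermartingale. Together with \eqref{eq:norms}, this proves (ii).
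\end{proof}

\subsection{Small scales, tracers and enhanced dissipation}

\begin{corollary}\label{cor}
Let the noise be admissible, let $\omega$ be an $M$-solution, and let $0<\beta'<\beta$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Suppose that $\nu=0$ and $\omega_0\ne0$. Almost surely $\omega_t\rightharpoonup0$ in $L^2$, and no sequence $\omega_{t_i}$ with $t_i\to\infty$ converges strongly. For every $s>0$, with the value $+\infty$ allowed,
\[
\liminf_{t\to\infty}\,t^{-s\beta'/2}\|\omega_t\|_s>0\qquad\text{almost surely.}
\]
\item If $\omega$ is statistically stationary, then $\omega=0$.
\item Let $g$ be a tracer, that is, a solution of \eqref{eq:general} with $b=u$, $Y_k=X_k$, $Z_i=R_i$ and $|g|\le1$. Then
\[
\E\,\cQ(g_t)\le C(1+M^2)(1+t)^{-\beta/2}.
\]
\item If $\nu>0$, then $\E\|\omega_t\|^2\le CM^2\nu^{-1}t^{-1-\beta}$. Thus the enstrophy is dissipated by times of order $\nu^{-1/(1+\beta)}\ll\nu^{-1}$.
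\end{enumerate}
\end{corollary}

\begin{proof}
For (i), we have $\|\omega_t\|=\|\omega_0\|$ by \eqref{eq:enstrophy}, while $\cE(\omega_t)\to0$. Interpolation gives $\|\omega_t\|_s\ge\|\omega_0\|^{1+s}\cE(\omega_t)^{-s/2}$. Part (ii) is immediate from \eqref{eq:rate}.

For (iii), let $y(t)=\E\,\cQ(g_t)$. Proposition~\ref{prop:Q} and Young's inequality give
\[
y'\le-\tfrac12c_1y+C\,\E\,\cQ(\omega_t)
\]
in integrated form. By \eqref{eq:norms} and \eqref{eq:rate}, $\E\,\cQ(\omega_t)\le CM^2(1+t)^{-\beta/2}$. Gronwall's lemma gives the claim.

For (iv), the enstrophy is nonincreasing by \eqref{eq:enstrophy}. Hence \eqref{eq:energy} yields
\[
\nu t\,\E\|\omega_t\|^2\le2\nu\,\E\int_{t/2}^t\|\omega_r\|^2\dd r\le\E\,\cE(\omega_{t/2}).\qedhere
\]
\end{proof}

\begin{remark}[Sharpness]
Let $\nu=0$. On $\Sp^2$, if $q_\ell=0$ for all $\ell\ge2$, then the $X_k$ commute with $\Delta$ and the energy is conserved. Theorem~\ref{thm:main} therefore characterizes the smooth isotropic noises on the sphere that mix.

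Also, the decay is never faster than exponential when $\omega_0\neq0$. By Lemma~\ref{lem:pdo} with $d=-2$, the process $\log\cE(\omega_t)$ has bounded drift and diffusion coefficients. Hence $\liminf_{t\to\infty}t^{-1}\log\cE(\omega_t)\ge-C$ almost surely.
\end{remark}

\begin{remark}[Limits of the argument]
We do not prove exponential decay when $M$ is large compared with the noise, and we do not claim that the exponent in \eqref{eq:introrate} is optimal. On the torus we need the exact sign of $\delta$, so general smooth noises are not covered there. The results make no assertion about the deterministic equations.
\end{remark}

\appendix
\section{Technical results}

For $\eta>0$ define, on functions of mean zero,
\begin{equation}\label{eq:Keta}
K_\eta=\sqrt{2/\pi}\int_\eta^\infty S_{2t}\,t^{-1/2}\dd t ,
\end{equation}
and let $K_\eta$ vanish on constants. Its symbol is $\mu^{-1/2}\operatorname{erfc}(\sqrt{2\eta\mu})$, which increases to $\mu^{-1/2}$ as $\eta\downarrow0$.

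\subsection{Commutators with smooth fields}

\begin{lemma}\label{lem:pdo}
Let $d\in\{0,-1,-2\}$ and $K=\phi(-\Delta)$, where $|\phi^{(i)}(\mu)|\le A_i(1+\mu)^{d/2-i}$ for all $i\ge0$ and $\mu\ge0$. There are $j$ and $C$, depending only on $\Sigma$ and $(A_i)$, such that
\[
\|\ad_Y^pK\|_{H^{d/2}\to H^{-d/2}}\le C\|Y\|_{C^j}^p,\qquad p=1,2,3,
\]
for every smooth vector field $Y$.
\end{lemma}

\begin{proof}
We use three standard facts of pseudodifferential calculus on a closed manifold \cite[Chapters II and XII]{Ta}. First, the operators $\phi(-\Delta)$ form a bounded set in the class $\Psi^d_{1,0}$. Second, $(Y,K)\mapsto[Y,K]$ is a continuous bilinear map from smooth fields and $\Psi^d_{1,0}$ into $\Psi^d_{1,0}$. Third, $\Psi^d_{1,0}$ embeds continuously in the bounded operators from $H^{d/2}$ to $H^{-d/2}$. Apply the second fact $p$ times.
\end{proof}

The lemma applies, uniformly in $\eta\in[0,1]$, to $S_{2\eta}$, $K_\eta$ and $(-\Delta)^{-1}S_\eta$, with $d=0,-1,-2$ respectively. Indeed, the spectrum of $-\Delta$ does not meet $(0,1)$, so the last two symbols may be cut off near $\mu=0$.

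\subsection{Flux estimate}

The next proof adapts the commutator argument of Constantin, E and Titi \cite{CET} to the heat semigroup. It places the $L^\infty$ norm on the scalar, so that no Lipschitz bound on the velocity is needed.

\begin{lemma}\label{lem:flux}
Let $f\in L^\infty$ have mean zero, and let $b\in H^{1/2}$ be divergence-free. For all $t,\eta>0$,
\begin{align}
|\langle f,b\cdot\nabla S_{2t}f\rangle|&\le\|f\|_{L^\infty}\|\nabla S_tf\|\Big(2\sum_i\langle b^i,(1-S_t)b^i\rangle\Big)^{1/2},\label{eq:flux1}\\
|\langle f,b\cdot\nabla K_\eta f\rangle|&\le C\|f\|_{L^\infty}\|b\|_{H^{1/2}}\,\cQ(f)^{1/2},\label{eq:flux2}
\end{align}
where $C$ depends only on $\Sigma$.
\end{lemma}

\begin{proof}
\textbf{Step 1: one scale.}
Let $g=S_tf$, and let $H_t(x,y)\ge0$ be the heat kernel. Since $R_i$ commutes with $S_t$,
\[
\langle f,b\cdot\nabla S_{2t}f\rangle=\sum_i\langle S_t(fb^i),R_ig\rangle .
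\]
We subtract $\sum_i\langle b^ig,R_ig\rangle=\frac12\int b\cdot\nabla(g^2)=0$ and obtain
\[
\langle f,b\cdot\nabla S_{2t}f\rangle=\sum_i\iint H_t(x,y)f(y)\big(b^i(y)-b^i(x)\big)R_ig(x)\dd x\dd y .
\]
Now $\sum_i|R_ig|^2=|\nabla g|^2$ and
\[
\iint H_t(x,y)|b^i(y)-b^i(x)|^2\dd x\dd y=2\langle b^i,(1-S_t)b^i\rangle .
\]
The Cauchy--Schwarz inequality gives \eqref{eq:flux1}.

\step{Step 2: integration over scales.}
By the spectral theorem,
\[
\int_0^\infty t^{1/2}\|\nabla S_tf\|^2\dd t=C\cQ(f),\qquad
\int_0^\infty t^{-3/2}\langle b^i,(1-S_t)b^i\rangle\dd t=C'\|(-\Delta)^{1/4}b^i\|^2 .
\]
Integrate \eqref{eq:flux1} against $t^{-1/2}\dd t$, write $t^{-1/2}=t^{1/4}t^{-3/4}$, and apply the Cauchy--Schwarz inequality in $t$. This gives \eqref{eq:flux2}.
\end{proof}

\section*{Data availability statement}
This work is theoretical and uses no data.

\end{document}
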